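\documentclass[fleqn,centertags]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem*{prop}{Proposition}
\newtheorem*{lemma}{Lemma}
\newtheorem*{cor}{Corollary}
\numberwithin{equation}{section}

\def\SL{\operatorname{SL}}
\def\Tr{\operatorname{Tr}}
\def\diag{\operatorname{diag}}
\def\disc{\operatorname{disc}}
\def\adj{\operatorname{adj}}
\def\Nm{\mathrm{N}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\A{{\mathbb A}}
\def\F{{\mathbb F}}
\def\cO{{\mathcal O}}
\def\cP{{\mathcal P}}
\def\cK{{\mathcal K}}
\def\cN{{\mathcal N}}
\def\cS{{\mathcal S}}
\def\cW{{\mathcal W}}
\def\fp{{\mathfrak p}}
\def\G{{\mathrm G}}
\def\Gh{\widehat{\mathrm G}}
\def\Gt{\widetilde{\mathrm G}}
\def\Gah{\widehat{\Gamma}}

\begin{document}
\title{Counting lattices in $\SL_3$ and the congruence subgroup problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Serre's congruence subgroup conjecture for the lattices in $\SL_3(\R)$ and $\SL_3(\C)$, including the cocompact ones, and deduce the growth type of the number of lattices of bounded covolume in these groups. The main ingredient is a statistical result on the units of cubic fields.
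\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Wang~\cite{W}, a simple Lie group $H$ of real rank at least $2$ has only finitely many conjugacy classes of lattices of covolume at most $x$. Let $L_H(x)$ be their number. Belolipetsky~\cite{B}, using a bound of Ellenberg and Venkatesh for the number of fields, showed that at most $x^{C(\log x)^\epsilon}$ of these classes are maximal. Belolipetsky and Lubotzky~\cite{BL} then proved that $L_H(x)\ge x^{c\log x}$. The growth of $L_H(x)$ is therefore governed by the subgroups of finite index. The matching upper bound in~\cite{BL} is conditional, because it assumes Serre's conjecture~\cite{Se} that these subgroups are essentially all congruence subgroups.

Serre's conjecture is known for the non-uniform lattices and for many uniform ones (see the survey~\cite{PR3}). The proofs use unipotent elements or large semi-simple subgroups. An anisotropic group of type $\mathrm A_2$ may have no proper connected subgroups other than tori. For such groups the best results in the literature concern $S$-arithmetic subgroups with $S$ infinite: Prasad and Rapinchuk~\cite{PR2} treated sets $S$ containing a generalized arithmetic progression, and Rapinchuk~\cite{R} recently treated sets of positive density. We know of no published proof for any uniform lattice in $\SL_3(\R)$ or $\SL_3(\C)$.
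\medskip

Let $k$ be a number field and $\G$ an absolutely almost simple, simply connected $k$-group of type $\mathrm A_2$. Let $C$ be its congruence kernel, that is, the kernel of the map from the profinite completion of $\G(\cO_k)$ to its congruence completion.

\begin{theorem}
{\bf A.} Suppose that $\G(k_{v_0})\cong\SL_3(k_{v_0})$ for some archimedean place $v_0$ of $k$. Then $C$ is central and cyclic, and its order divides the number of roots of unity in $k$. If $\G$ is non-compact at some real place, in particular if $v_0$ is real, then every subgroup of finite index in $\G(\cO_k)$ is a congruence subgroup.
\medskip

\noindent{\bf B.} Let $H$ be $\SL_3(\R)$ or $\SL_3(\C)$. There are constants $c_1,c_2>0$ such that for sufficiently large $x$
$$
x^{c_1\log x}\le L_H(x)\le x^{c_2\log x}.
$$
\end{theorem}

The proof uses the Margulis--Platonov description of the normal subgroups of $\G(k)$. For inner forms and for unitary groups of hermitian forms over fields this is a published theorem (see~\cite{PR3}). For unitary groups of division algebras it is proved in the recent preprint~\cite{O}. Part~A for the latter groups, and hence part~B, depends on that preprint. We make no assumption on zeros of $L$-functions.
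\medskip

Let us outline the argument. We count in two ways the elements $t$ of a lattice $\Gamma$ such that $t$ is a square modulo a prime $v$ and commutes with a unit $u$ which is not. If $C$ is not central, then a finite quotient of $\Gamma$ has many conjugates under the commensurator which behave like independent random variables. The unit $u$ forces coincidences among them, and property~(T) shows that such $t$ are polynomially rare. This is the upper bound of Section~4. On the other hand, in higher rank the centralizer of $t$ contains a unit independent of $t$. We cannot write this unit down, but it defines a class in a $2$-Selmer group, and Selmer classes can be counted on average. In Section~3 we show in this way that, for a positive proportion of characteristic polynomials, the unit is a non-square modulo one of finitely many fixed primes. This gives the incompatible lower bound of Section~5.

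The idea of testing centrality on centralizers of regular elements comes from Prasad and Rapinchuk~\cite{PR2}, and the passage to a chief factor of $C$ is standard (see~\cite{L}). The count of Selmer classes follows Bhargava's method~\cite{Bh1,Bh2}. Its closest predecessor is the work of Shankar, Siad and Swaminathan~\cite{SSS} on cubic fields over $\mathbb Q$ generated by a unit, which combines that method with counting on symmetric varieties as in~\cite{DRS,EM}.

\section{Preliminaries on the congruence kernel}

\subsection{}\label{s21}
We write $\A=k_\infty\times\A_f$ for the ad\`eles of $k$ and $|\cdot|$ for the normalized absolute value of $k_{v_0}$, which is the square of the usual one if $v_0$ is complex. For isotropic $\G$ part~A is known~\cite{BMS,Ra,PR1}, so we assume that $\G$ is anisotropic.

The group $\G$ is the special unitary group of a central simple algebra of degree $3$ over a quadratic \'etale $k$-algebra $E$. The inner forms are those with $E=k\times k$. A bar denotes the conjugation of $E/k$. The place $v_0$ splits in $E$. We call a finite place $v$ \emph{split} if it splits in $E$ and $\G(k_v)\cong\SL_3(k_v)$.

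For each finite $v$ fix a maximal torus $\mathrm T_v$ over $k_v$ and a compact open subgroup $K_v$ containing the maximal compact subgroup of $\mathrm T_v(k_v)$. We do this so that $K=\prod K_v$ is open in $\G(\A_f)$, and we put $\Gamma=\G(k)\cap K$. Let $\Sigma$ be a finite set of finite places, containing the divisors of $6$, outside of which $E/k$ is unramified and $K_v$ is hyperspecial. We shall enlarge $\Sigma$ finitely many times.

\subsection{}\label{s22}
Let $\Gh$ be the completion of $\G(k)$ with respect to all subgroups of finite index in $\Gamma$. There is an exact sequence
$$
1\to C\to\Gh\stackrel{\pi}{\to}\G(\A_f)\to1,
$$
and $\Gah=\pi^{-1}(K)$ is the profinite completion of $\Gamma$. Let $C_0$ be the closure of $[C,\Gh]$, and put $\mu=C/C_0$ and $\Gt=\Gh/C_0$. Given the Margulis--Platonov property, the following results are due to Prasad and Rapinchuk.

\begin{itemize}
\item[(a)] (\cite[Main Theorem]{PR1}) The group $\mu$ is cyclic, and its order $e$ divides the number of roots of unity in $k$. It is trivial if $\G$ is non-compact at a real place. The analogous group for $S$-arithmetic subgroups is trivial if $S$ contains a split place.
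\item[(b)] (\cite[Theorem B]{PR2}; see also~\cite{R}) If $S$ consists of the archimedean places and all but finitely many split places, then the $S$-congruence kernel is trivial.
\end{itemize}
Thus part~A is the statement that $C_0=1$.

We add the divisors of $e$ to $\Sigma$. Let $v\notin\Sigma$ be split, with residue characteristic $p$ and uniformizer $\varpi$. Let $\Gt_v$ be the commutator subgroup of the preimage of $\G(k_v)$ in $\Gt$. It is normal in $\Gt$, has no non-trivial finite quotient, and commutes with the preimages of the other local factors. It is contained in every subgroup of that preimage which maps onto $\G(k_v)$. Pro-$p$ subgroups of $\G(k_v)$ lift uniquely to $\Gt$.

By the last assertion of (a) we have $\mu\subset\Gt_v$. By the description of central extensions of $\SL_3(k_v)$ through the norm residue symbol~\cite{Mat,Mo}, this gives:
\begin{itemize}
\item[(c)] If the $\lambda_i$ are units and $\lambda_1/\lambda_2$ is a primitive root modulo $v$, then the commutator of lifts of $\diag(\varpi,\varpi^{-1},1)$ and $\diag(\lambda_1,\lambda_2,\lambda_3)$ generates~$\mu$.
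\end{itemize}

\subsection{}\label{s23}
From here to the end of~\ref{s52} we suppose that $C_0\ne1$. Among the proper open subgroups of $C_0$ which are normal in $\Gah$ choose a maximal one $C_1$, and put $\Psi=C_0/C_1$. Let $C'$ be the intersection of the $\Gh$-conjugates of $C_1$, and put $D=C_0/C'$.

There are two cases. If $\Psi$ is elementary abelian, let $\Psi^*\subset D^*$ be the character groups of $\Psi$ and $D$. Otherwise $\Psi$ and $D$ are direct products of non-abelian simple groups, and we let $\Psi^*\subset D^*$ be their sets of simple quotients. The group $\Gt$ acts on $D^*$, and $\Gah$ acts on $\Psi^*$ irreducibly in the first case and transitively in the second. To treat the cases together, we regard all elements of $D^*$ as non-zero in the second case.

Choose an open normal subgroup $N$ of $\Gah$ with $N\cap C=C_1$. After shrinking $N$ and enlarging $\Sigma$ we may assume that $\pi(N)=K'=\prod K'_v$ with $K'_v=K_v$ for $v\notin\Sigma$, and that $\Sigma$ contains the divisors of $\#\Psi$. Let $\phi:\Gah\to\Gah/N$ be the quotient map and put $\Delta=NC_0$. Then $\phi(\Delta)=\phi(C_0)=\Psi$.

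The group $\Delta/C_0$ is the image of a splitting $s:K'\to\Gt$. Since $[N,C_0]\subset C_1$, the group $s(K')$ fixes $\Psi^*$ pointwise. We denote by $\kappa:\pi^{-1}(K')\to\mu$ the homomorphism with kernel $\Delta$ which extends the projection $C\to\mu$. It is invariant under conjugation by $\Gah$.

Call a split place $v\notin\Sigma$ \emph{active} if $\Gt_v$ fixes no non-zero element of $\Psi^*$.

\begin{prop}
There are infinitely many active places.
\end{prop}

\begin{proof}
Suppose not, and let $\Theta$ be the set of split places outside $\Sigma$ which are not active. For $v\in\Theta$ the elements of $\Psi^*$ fixed by $\Gt_v$ form a $\Gah$-stable set, so they exhaust $\Psi^*$. As $\Gt_v$ is normal, it acts trivially on $D^*$.

In the abelian case its preimage in $\Gh/C'$ then centralizes $D$. In the non-abelian case the preimage acts on each simple factor by inner automorphisms, because $\Gt_v$ has no finite quotient. In both cases the centralizer of $D$ in $\pi^{-1}(\G(k_v))/C'$ maps onto $\G(k_v)$. This centralizer acts trivially on $D$ and on $\mu$, so its commutator subgroup centralizes $C/C'$.

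Write $\G(\A_f)=\G_\Theta\times\G^\Theta$. Let $Z$ be the centralizer of $C/C'$ in $\pi^{-1}(\G_\Theta)/C'$, and let $Z'$ be the closure of its commutator subgroup. Both are normal in $\Gh/C'$, and we have just seen that they map onto $\G_\Theta$. So $(\Gh/C')/Z'$ is an extension of $\G^\Theta$ by a profinite group, and $\G(k)$ is dense in it. By~\ref{s22}(b) this profinite group is trivial, that is, $C/C'\subset Z'$.

For $y\in\pi^{-1}(\G^\Theta)/C'$, the map $z\mapsto[y,z]$ sends $Z$ to $Z\cap(C/C')$, which is central in $Z$. This map is therefore a homomorphism to an abelian group and is trivial on $Z'$. Hence $C/C'$ is centralized by $\pi^{-1}(\G^\Theta)$ as well as by $Z$, and so it is central in $\Gh/C'$. This gives $C'\supset C_0$, a contradiction.
\end{proof}

\subsection{}\label{s24}
By a \emph{shell} around an element $a$ of a product of semi-simple groups we mean a set $\cK a\cK$. Here $\cK$ is a fixed compact neighbourhood of $1$ which is a product over the factors and is bi-invariant under a maximal compact subgroup. For a diagonal $a\in\SL_3(k_{v_0})$ the volume of a shell is $\asymp\prod_{i<j}\max(|a_i/a_j|,|a_j/a_i|)$.

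We use property~(T) in the following quantitative form (see~\cite{Oh}). There is $\delta_0>0$ such that, in every unitary representation of $\SL_3(k_{v_0})$ without invariant vectors, the average over a shell around $a$ has norm $\ll\|a\|^{-\delta_0}$. Here $\|a\|$ is the largest absolute value of an entry.

Let $a_Y\in\SL_3(k_{v_0})$ be diagonal with entries of absolute values $Y,1,Y^{-1}$. Let $\cS_Y$ be a shell around $a_Y$ in $\G(k_\infty)$. Its volume is $\asymp Y^4$.

\begin{lemma}
Uniformly in the subgroup $\Gamma'\subset\Gamma$ of finite index and in $\gamma\in\Gamma$,
$$
\#(\Gamma'\gamma\cap\cS_Y)\ll Y^4\big([\Gamma:\Gamma']^{-1}+Y^{-\delta_0}\big).
$$
\end{lemma}

\begin{proof}
Let $\cN$ be a neighbourhood of $1$ which injects into $\Gamma\backslash\G(k_\infty)$. Let $f$ and $f'$ be the indicator functions of the images of $\cN$ and $\gamma\cN$ in $\Gamma'\backslash\G(k_\infty)$. The number to be estimated is $\ll\iint f(x)f'(xy)\,dx\,dy$, where $y$ runs over a larger shell. The constant components of $f$ and $f'$ give the first term. By strong approximation the constants are the only $\G(k_{v_0})$-invariant functions, so the remaining components give the second term.
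\end{proof}

\section{Number theoretic results}

\subsection{}\label{s31}
An element of $\G$ with reduced trace $b$ has characteristic polynomial
$$
P_b(x)=x^3-bx^2+\bar bx-1,
$$
whose discriminant is $\disc(b)=(b\bar b)^2+18b\bar b-4b^3-4\bar b^3-27$. For $b\in\cO_E$ let $l=E[x]/(P_b)$, let $t$ be the class of $x$, and put $R=\cO_E[t]$. The bar extends to $l$ by $\bar t=t^{-1}$. Its fixed algebra $l^+$ is cubic over $k$, and $l=l^+\otimes_kE$. Differentiating the identity $\bar P_b(x)=-x^3P_b(1/x)$ gives
\begin{equation}\label{e31}
\overline{P_b'(t)}=t^{-1}P_b'(t).
\end{equation}

For each $v\in\Sigma$ choose a regular element $t_v\in\mathrm T_v(k_v)\cap K'_v$, and for each archimedean $v\ne v_0$ choose a regular semi-simple $t_v\in\G(k_v)$. The trace map from the centralizer of $t_v$ to $E_v$ is a local isomorphism at $t_v$. Choose also three large split places $v_1,v_2,v_3\notin\Sigma$. Let $\cP(Y)$ be the set of $b\in\cO_E$ satisfying the following conditions.
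\begin{itemize}
\item[(i)] Both components of $b$ in $E_{v_0}=k_{v_0}^2$ have absolute value in $[Y,2Y]$.
\item[(ii)] At each $v\in\Sigma$ and each archimedean $v\ne v_0$, the element $b$ lies in a fixed small neighbourhood of the trace of $t_v$. On this neighbourhood $\disc(b)$ is bounded away from $0$, and $b$ is the trace of an element close to $t_v$ in the centralizer of $t_v$. For $v\in\Sigma$ this element lies in $K'_v$.
\item[(iii)] The polynomial $P_b$ is separable modulo $v_1,v_2,v_3$. It has no root modulo $v_1$ and one root modulo $v_2$. Modulo $v_3$ it has three roots, and the ratio of two of them is a primitive root.
\item[(iv)] The order $R$ is maximal outside $\Sigma$.
\end{itemize}

By (iii), $l^+$ is a field and $P_b$ has Galois group $S_3$ over each field factor of $E$. By (i), for large $Y$ its roots at $v_0$ lie in $k_{v_0}$ and have absolute values $\asymp Y,1,Y^{-1}$. The norm of $\disc(b)$ is $\asymp Y^4$. By (ii) and (iv) the index of $R$ in the maximal order $\cO_l$ is bounded.

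\subsection{}\label{s32}
The following sieve argument is modelled on Hooley's~\cite{Ho}.

\begin{prop}
If $\Sigma$ is large enough, then $\#\cP(Y)\gg Y^2$.
\end{prop}

\begin{proof}
Conditions (i)--(iii) are satisfied by $(c+o(1))Y^2$ elements with $c>0$, and these are equidistributed modulo any fixed ideal prime to $\Sigma$ and the $v_i$. This is Weyl's theorem, since every ideal of finite index in $\cO_E$ is dense in the product of the $E_v$ over the archimedean $v\ne v_0$. If $R$ is not maximal above a prime $\fp\notin\Sigma$ of $k$, then $\fp$ divides its index, and $\fp^2\mid\disc(b)$.

Write $b=x+y\theta$ with a fixed $\theta\in E^\times$ satisfying $\bar\theta=-\theta$. Then $x$ and $y$ lie in a fixed fractional ideal of $k$. They are $\ll Y$ at $v_0$ and bounded at the other archimedean places. By the product formula, $\ll1+Y/\Nm\mathfrak a$ such numbers lie in any residue class modulo an ideal $\mathfrak a$.

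As a polynomial in $x$, $\disc(b)$ is monic, quartic and squarefree, so its own discriminant is a non-zero polynomial $r(y)$. For $\fp\notin\Sigma$ we may assume that $r$ is non-zero modulo $\fp$ and that $\theta$ and the denominators above are units at $\fp$. Suppose $\fp^2\mid\disc(b)$. If $\fp\nmid r(y)$, then $x$ lies in one of at most four classes modulo $\fp^2$. If $\fp\mid r(y)$, then $(x,y)$ lies in one of $O(1)$ classes modulo $\fp$. So the condition $\fp^2\mid\disc(b)$ has density $O(\Nm\fp^{-2})$ and holds for $\ll Y^2/\Nm\fp^2+Y$ of our elements.

Take $\Sigma$ so large that the sum of these densities is less than $1/2$. For any fixed $M$, the primes of norm at most $M$ then remove at most half of the elements. The primes with $M<\Nm\fp\le Y\sqrt{\log Y}$ remove $\ll Y^2/M+Y^2/\sqrt{\log Y}$ of them.

Finally, if $R$ is not maximal above a prime of larger norm, then the discriminant of $l^+$ is $\ll Y^2/\log Y$. There are $\ll Y^2/\log Y$ such cubic extensions of $k$~\cite{DW}. Each of them arises from $O(1)$ values of $b$. Indeed, the archimedean absolute values of the unit $t$ are prescribed up to bounded factors and permutations, and there are only boundedly many algebraic integers of bounded degree with bounded conjugates. Taking $M$ large completes the proof.
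\end{proof}

\subsection{}\label{s33}
For $b\in\cP(Y)$ let
$$
U=\{u\in\cO_l^\times:\ u\bar u=1,\ \Nm_{l/E}(u)=1\}.
$$
We say that a split place $v\notin\Sigma$ \emph{detects} $b$ if the following two conditions hold. First, $P_b$ has three distinct roots in the residue field of $v$, and they are all squares. Second, some $u\in U$ is not a square modulo $v$.

\begin{prop}
Every infinite set of split places contains a finite subset $V$ such that, for all large $Y$, at least half of the elements of $\cP(Y)$ are detected by a place in $V$.
\end{prop}

The proof occupies the rest of this section. Implied constants do not depend on $V$, but the rate of convergence in $o(1)$ may.

\subsection{From units to symmetric matrices}\label{s34}
The group $\SL_3$ acts on symmetric matrices $Z=(z_{ij})$ by $g\cdot Z=gZg^{\mathsf T}$. We write $m(Z)=z_{11}z_{22}-z_{12}^2$. Put $X=Y^{1/3}$. Let $a\in\SL_3(E_{v_0})$ be the pair of diagonal matrices whose entries have absolute values
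$$
(X^{-1},X^{1/2},X^{1/2})\quad\text{and}\quad(X^{1/2},X^{1/2},X^{-1}).
$$

Let $v\notin\Sigma$ be a split place with residue field $\F_q$, and let $d$ be a unit at $v$. A symmetric matrix over $\cO_E/v$ with determinant $d$ is a pair $(Z_1,Z_2)$ of forms over $\F_q$. Let $\cW_v$ be the set of such pairs with the following two properties.
\begin{itemize}
\item The characteristic polynomial $P$ of $Z_1^{-1}Z_2$ has three distinct roots $\lambda_i$ in $\F_q$, all squares.
\item For the eigenvectors $\xi_i$, the numbers $P'(\lambda_i)Z_1(\xi_i,\xi_i)$ do not all lie in one square class.
\end{itemize}

There are $(1+o(1))q^{10}$ pairs in total and $(1/24+o(1))q^2$ admissible polynomials $P$. Simultaneous diagonalization shows that each such $P$ corresponds to four $\SL_3(\F_q)$-orbits, each with a stabilizer of order $4$. Three of the four orbits lie in $\cW_v$. Thus $\cW_v$ has density at least $1/40$ when $q$ is large.

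\begin{lemma}
There are a finite set $\mathcal D\subset\cO_k\setminus\{0\}$ and a compact set $\Omega$ of symmetric matrices over $E\otimes\R$ such that, for large $Y$, one can attach to each $b\in\cP(Y)$ a symmetric matrix $Z$ over $\cO_E$ with the following properties.
\begin{itemize}
\item[(a)] $\det Z\in\mathcal D$, and the characteristic polynomial of $Z^{-1}\bar Z$ is $P_b$.
\item[(b)] Every $\SL_3(k)$-translate of $Z$ has $z_{11}\ne0$ and $m\ne0$ in $E$.
\item[(c)] Some $\SL_3(k_\infty)$-translate of $Z$ lies in $a\cdot\Omega$.
\item[(d)] If $v$ is a split place outside a fixed finite set and $Z\bmod v\in\cW_v$, then $v$ detects $b$.
\end{itemize}
\end{lemma}

\begin{proof}
The group $U$ is the unit group of a torus which is anisotropic over $k$ and has rank $2$ over $k_{v_0}$. So $U$ has rank at least $2$, and we can choose $u\in U$ outside $U^2\cup tU^2$.

Neither $u$ nor $u/t$ lies in $E^\times l^{\times2}$. Indeed, suppose that an element of $U$ equals $cx^2$ with $c\in E^\times$. Taking norms shows that $c$ is a square, so the element equals $y^2$ with $y\in l$. Multiplying $y$ by a square root of $1$ in $E$ we get $\Nm_{l/E}(y)=1$. Then $y\bar y=\pm1$ has norm $1$, and so $y\in U$.

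Let $M=\{x\in\cO_l:\bar x=ux\}$. This $\cO_k$-module contains $x+u^{-1}\bar x$ for every $x\in\cO_l$. Applying this to $x$ and to $\theta x$, for $\theta\in\cO_E$, gives $(\theta-\bar\theta)\cO_l\subset\cO_EM$. Hence $\cO_EM$ has bounded index in $\cO_l$.

Choose a basis of a free submodule of bounded index in $M$, and let $Z$ be the Gram matrix in this basis of the form
$$
\langle x,y\rangle=n\Tr_{l/E}\big(uxy/P_b'(t)\big).
$$
Here $n$ is a fixed integer which makes the form integral on $\cO_l$. By~\eqref{e31} we have $\overline{\langle x,y\rangle}=\langle x,ty\rangle$ for $x,y\in M$. So $Z^{-1}\bar Z$ is the matrix of multiplication by $t$, and $\det Z\in\cO_k$. The form is $n$ times a unimodular form on $R$, so $\det Z$ has bounded norm. Multiplying a basis vector by a unit of $\cO_k$ moves $\det Z$ into a fixed finite set. This proves (a).

For (b) we use Euler's formula. It shows that $\Tr(\xi/P'_b(t))=\Tr(t\xi/P'_b(t))=0$ holds only for $\xi\in E$. If $z_{11}=0$, then the first basis vector $x$ is invertible in $l$ and satisfies $\langle x,x\rangle=\langle x,tx\rangle=0$. This gives $ux^2\in E^\times$, which is impossible.

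If $m=0$, then both $Z$ and $\bar Z$ are degenerate on the $E$-span of the first two basis vectors. Let $x\in l^\times$ span its orthogonal complement for $Z$. Then $t^{-1}x$ spans its orthogonal complement for $\bar Z$, and both vectors are isotropic for the respective forms. So $\langle x,x\rangle=\langle x,t^{-1}x\rangle=0$ and $ux^2/t\in E^\times$, which is again impossible.

To prove (c) at $v_0$, diagonalize the two components of $Z$ simultaneously. The ratios of their diagonal entries are the roots of $P_b$. Acting by the diagonal torus we can therefore give these entries the orders of magnitude $(X^{-2},X,X)$ and $(X,X,X^{-2})$.

At any other archimedean place $v$, the space $M\otimes k_v$ equals $x_0l_v^+$ for some invertible $x_0$, and $ux_0^2=x_0\bar x_0\in l_v^+$. Rescaling $x_0$, we identify the form with $n\Tr(\alpha xy/P_b'(t))$ on $l_v^+$, where $\alpha^2=1$. By (ii) this form has a bounded Gram matrix whose determinant is bounded away from $0$. Since $\det Z\in\mathcal D$, this proves (c).

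Finally, suppose that $v$ divides neither $n$ nor the bounded indices above, and that $P_b$ has distinct roots $\lambda_i$ modulo $v$. The value of the first component of the form on the idempotent belonging to $\lambda_i$ is $nu_i/P_b'(\lambda_i)$, where $u_i$ is the corresponding residue of $u$. This gives (d).
\end{proof}

\subsection{Averaging}\label{s35}
Let $V$ be a finite set of split places of large norm to which (d) applies and which do not divide the elements of $\mathcal D$. Fix $d\in\mathcal D$ and a compact symmetric neighbourhood $\cN$ of $1$ in $\SL_3(E\otimes\R)$.

For $g\in\SL_3(k_\infty)$ let $\nu(g)$ be the number of symmetric matrices $Z$ over $\cO_E$ with the following properties: $\det Z=d$, condition (b) holds, $Z\bmod v\notin\cW_v$ for all $v\in V$, and $g^{-1}\cdot Z\in\cN a\cdot\Omega$.

Different values of $b$ give different $\SL_3(\cO_k)$-orbits, and their stabilizers have order at most $4$. By (c) and (d), the number of undetected $b$ with $\det Z=d$ is therefore
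$$
\ll\int_{\SL_3(\cO_k)\backslash\SL_3(k_\infty)}\nu(g)\,dg.
$$
We shall prove that this integral is
\begin{equation}\label{e32}
\ll\big((39/40)^{\#V}+o(1)\big)Y^2.
\end{equation}
Together with Proposition~\ref{s32}, this gives Proposition~\ref{s33} once $\#V$ is large.

We use reduction theory, concentrating the torus coordinates at $v_0$ by means of the unit theorem. The quotient is then covered by cells of the following kind. A cell is contained in $\xi w\cK$, where $\xi$ belongs to a finite subset of $\SL_3(k)$, the set $\cK$ is fixed and compact, and $w\in\SL_3(k_{v_0})$ is diagonal. The absolute values $w_i$ of the entries of $w$ run over dyadic values with
$$
w_1\ll w_2\ll w_3,\qquad w_1w_2w_3=1.
$$
The cell has volume $\ll(w_1/w_3)^2$.

\subsection{The cusp}\label{s36}
We claim that on each cell
\begin{equation}\label{e33}
\nu(g)\ll_\epsilon Y^{2+\epsilon}\,w_3/w_1.
\end{equation}
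Replace $Z$ by a fixed integer multiple of $\xi^{-1}\cdot Z$, which changes $d$ by a fixed factor. The entries are then integral, satisfy $|z_{ij}|\ll Xw_iw_j$ at both places above $v_0$, and are bounded at the other archimedean places. Since $z_{11}\ne0$, we may assume $Xw_1^2\gg1$. Then $Xw_iw_j\gg1$ for all $i,j$, and $w_3\ll X$.

Consider the component of $Z$ in a field factor of $E$. Let $\mathfrak o$ be its ring of integers and $\rho\in\{1,2\}$ its number of places above $v_0$. The entry $z_{ij}$ takes $\ll(Xw_iw_j)^\rho$ values. All numbers below have conjugates of size $Y^{O(1)}$. So a non-zero number has $\ll Y^\epsilon$ factorizations into two such numbers, and the sum of $1/\Nm z$ over all non-zero such $z$ is $\ll Y^\epsilon$, where $\Nm$ is the absolute value of the norm. We show that the number of possible components is $\ll(X^3J)^\rho Y^\epsilon$, with $J$ given by this table:
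$$
\begin{array}{c|cc}
 & m\ne0 & m=0\\ \hline
z_{11}\ne0 & 1 & w_3/w_2\\
z_{11}=0 & w_2/w_1 & w_3/w_1
\end{array}
$$

Suppose first that $m\ne0$. Fix the upper left $2\times2$ block $Z_0$ and put $z=(z_{13},z_{23})^{\mathsf T}$. The equation $\det Z=d$ determines $z_{33}$ and requires
$$
z^{\mathsf T}\adj(Z_0)z\equiv-d\pmod m.
$$
This congruence has $\ll Y^\epsilon$ solutions modulo $Z_0\mathfrak o^2$, as we now check locally.

If there is a solution, the content of $Z_0$ divides $d$. At a prime $\fp\nmid2d$ dividing $m$ we can therefore diagonalize $Z_0$ with one unit entry, and there are at most two solutions. At a prime $\fp\mid2d$, either $m$ has bounded valuation, or $Z_0$ is equivalent to $\diag(\alpha,\beta)$ with $\alpha$ of bounded valuation. In the latter case the first coordinate of $z$ runs modulo $\alpha$, and the second, $z'$, satisfies $\alpha z'^2\equiv-d\pmod\be�ta$. In both cases the number of solutions is bounded.

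Two vectors $z$ in the same class differ by $Z_0c$, where $c\in\mathfrak o^2$ lies in a symmetric convex body of volume $\ll(X^2w_1w_2w_3^2)^\rho/\Nm m$. This body contains a ball of fixed radius, because $w_1,w_2\ll w_3$. So its number of lattice points is bounded by a multiple of its volume. The number of matrices is therefore
$$
\ll Y^\epsilon(X^2w_3)^\rho\sum_{Z_0}\frac1{\Nm m}.
$$
If $z_{11}z_{22}\ne0$, then $z_{12}$ and $m$ determine $Z_0$ up to $Y^\epsilon$ choices, and these blocks contribute $\ll(Xw_1w_2)^\rho Y^\epsilon$ to the sum. The blocks with $z_{22}=0$ have $m=-z_{12}^2$ and contribute $\ll(Xw_1^2)^\rho Y^\epsilon$. Likewise the blocks with $z_{11}=0$ contribute $\ll(Xw_2^2)^\rho Y^\epsilon$. This gives the first column of the table.

If $m=0$ and $z_{11}\ne0$, there are $\ll(Xw_1w_2)^\rho Y^\epsilon$ blocks $Z_0$. We have $z_{11}d=-(z_{11}z_{23}-z_{12}z_{13})^2$, so $z_{13}$ leaves at most two values of $z_{23}$. The total is $\ll(Xw_1w_2\cdot Xw_1w_3\cdot Xw_3^2)^\rho Y^\epsilon=(X^3w_3/w_2)^\rho Y^\epsilon$.

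If $m=z_{11}=0$, then $z_{12}=0$ and $z_{22}z_{13}^2=-d$. The total is $\ll(X^2w_2w_3^3)^\rho Y^\epsilon$, which is $\ll(X^3w_3/w_1)^\rho Y^\epsilon$ since $w_3\ll X$. This completes the table.

If $E$ is a field, condition (b) leaves only the entry $J=1$. If $E=k\times k$, it says that each of $z_{11}$ and $m$ vanishes in at most one component, so the product of the two values of $J$ is $\ll w_3/w_1$. This proves~\eqref{e33}.

Only $O(\log^2Y)$ cells contribute. Hence, for any fixed $\eta>0$, the cells with $w_3/w_1\ge Y^\eta$ contribute $o(Y^2)$ to the integral.

\subsection{The main body}\label{s37}
Let $\mathbf G=\SL_3(E\otimes\R)$ and $\Lambda=\SL_3(\cO_E)$, and let $\Lambda_V$ be the principal congruence subgroup of level $\prod_{v\in V}v$. For $x\in\mathbf G$ let $f(x)$ be the number of symmetric $Z$ over $\cO_E$ with $\det Z=d$ and $x^{-1}\cdot Z\in\cN\cdot\Omega$. Let $f_V(x)$ count those among them with $Z\bmod v\notin\cW_v$ for all $v\in V$.

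The function $f$ belongs to $L^{5/4}(\Lambda\backslash\mathbf G)$. To see this, use cells as in~\ref{s35} for each field factor of $E$, with $w$ concentrated at one place. The matrices counted satisfy $|z_{ij}|\ll w_iw_j$, and a non-zero determinant forces $w_2\asymp1$. There are then $\ll w_3^3$ of them, while the cell has volume $\ll w_3^{-4}$.

The group $\Lambda$ is transitive on the symmetric matrices of determinant $d$ modulo $\prod_{v\in V}v$. Averaging over $\Lambda/\Lambda_V$ shows that the mean of $f_V$ on $\Lambda_V\backslash\mathbf G$ is at most $(39/40)^{\#V}$ times the mean of $f$.

Let $\cS$ be a shell around $a$ in $\mathbf G$ which contains $\cN\cN a\cN$. Its volume is $\asymp X^6=Y^2$. If $Z$ is counted by $\nu(g)$ and $x\in g\cN$, then $Z$ is counted by $f_V(xy)$ for all $y$ in a translate of $\cN$ contained in $\cS$. Therefore
$$
\nu(g)\ll\int_{\cS}\int_{\Lambda_V\backslash\mathbf G}\psi_g(x)f_V(xy)\,dx\,dy,
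$$
where $\psi_g(x)=\#\{\gamma\in\Lambda_V:\gamma x\in g\cN\}$.

The integral of $\psi_g$ is the volume of $\cN$. On the cells with $w_3/w_1<Y^\eta$ we have $\sup\psi_g\ll Y^{c\eta}$ for a constant $c$. By~\ref{s24} and strong approximation, the average over $\cS$ has norm $\ll Y^{-\delta_1}$ on the functions of mean zero, for some $\delta_1>0$.

Split $f_V$ into the part where it is at most $Y^{\delta_1/2}$ and the remainder. The $L^1$-norm of the remainder is $O_V(Y^{-\delta_1/8})$. Applying the operator bound to the first part, we obtain
$$
\nu(g)\ll Y^2\Big((39/40)^{\#V}+O_V\big(Y^{c\eta-\delta_1/2}+Y^{c\eta-\delta_1/8}\big)\Big).
$$
For small $\eta$ the error term is $o(1)$. As the quotient in~\ref{s35} has finite volume, this and~\ref{s36} prove~\eqref{e32}, and with it Proposition~\ref{s33}. \qed

\section{Proof of the theorem. The upper bound}

In this section $v\notin\Sigma$ is a fixed active place, with residue field $\F_q$ of characteristic $p$ and uniformizer $\varpi$.

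\subsection{Conjugates of the finite quotient}\label{s41}
Identify $\G(k_v)/K_v$ with the set of lattices in $k_v^3$ which have the same covolume as $\cO_v^3$. The group $\Gah$ acts on this set through $K_v$. For each lattice $x$ choose $g_x\in\pi^{-1}(\G(k_v))$ taking $\cO_v^3$ to $x$. For $y\in\Gah$ fixing $x$ put
$$
\phi_x(y)=\phi(g_x^{-1}yg_x).
$$
If $\gamma\in\Gah$, then $g_{\gamma x}^{-1}\gamma g_x\in\Gah$. Hence
\begin{equation}\label{e41}
\phi_{\gamma x}(\gamma y\gamma^{-1})\ \text{ is conjugate to }\ \phi_x(y),
\end{equation}
by an element which does not depend on $y$.

The group $g_xs(K_v)g_x^{-1}$ fixes $g_x\Psi^*$ pointwise, and it contains the lift of every pro-$p$ subgroup of $\G(k_v)$ fixing $x$. The stabilizer of $x$ is a maximal subgroup of $\G(k_v)$, and $v$ is active. Consequently:
\begin{equation}\label{e42}
\text{no non-zero element of $g_x\Psi^*$ is fixed by a lift of an element moving $x$.}
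\end{equation}
Here the element and its lift are taken in $\G(k_v)$ and in $\Gt$, respectively.

\subsection{Independence}\label{s42}
Given a basis $\mathbf e_1,\mathbf e_2,\mathbf e_3$ of $\cO_v^3$, put $h=\diag(\varpi,\varpi,\varpi^{-2})$ and
$$
L_i=h^i\langle\mathbf e_1,\varpi^{-1}\mathbf e_2,\varpi^{-1}\mathbf e_3\rangle,\qquad i\ge1.
$$
Let $\Pi_i$ be the projective plane of $L_i/\varpi L_i$, with the coordinates given by the displayed basis. We regard its points as lattices between $\varpi L_i$ and $L_i$. They belong to $\G(k_v)/K_v$, and different planes are disjoint. Call a point \emph{generic} if its three coordinates are non-zero.

\begin{prop}
Let $\mathcal X$ be a finite set of generic points with at most $q$ points in each $\Pi_i$. Then the homomorphism $C_0\to\Psi^{\mathcal X}$, $c\mapsto(\phi_x(c))_x$, is surjective.
\end{prop}

\begin{proof}
If $\Psi$ is non-abelian, it suffices to show that the sets $g_x\Psi^*$ are pairwise disjoint. An element common to $g_x\Psi^*$ and $g_{x'}\Psi^*$ would be fixed by the lift of the stabilizer of $x'$, contrary to~\eqref{e42}.

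Let $\Psi$ be abelian. If the map is not surjective, there is a relation $\sum_{x\in\mathcal X}\chi_x=0$ with $\chi_x\in g_x\Psi^*$ not all zero. Choose $x_0\in\Pi_j$ with $\chi_{x_0}\ne0$ and $j$ as large as possible. Among the $q+1$ lines of $\Pi_j$ through $x_0$ there is a line $\ell$ containing no other point of $\mathcal X$.

Let $\xi_3$ be the third coordinate on $L_j$. Choose a primitive vector $\mathbf c\in L_j$ with $\xi_3(\mathbf c)=0$ whose reduction lies on $\ell$. Choose a linear form $\xi$ on $L_j$ with $\xi(\mathbf c)=0$ which reduces to an equation of $\ell$. The transvections
$$
n(\alpha,\beta):\ \mathbf y\mapsto\mathbf y+\big(\alpha\xi(\mathbf y)+\beta\xi_3(\mathbf y)\big)\mathbf c,\qquad\alpha,\beta\in\cO_v,
$$
form an abelian pro-$p$ group, which we lift to $\Gt$. Since $p\nmid\#\Psi$, we can average elements of $D^*$ over the subgroup $\{n(\alpha,0)\}$. Let $\mathrm{Av}$ be this average, and apply the operator $(1-n(0,1))\mathrm{Av}$ to the relation.

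If $x\in\Pi_i$ with $i<j$, then $n(0,1)$ is trivial on $L_i/\varpi L_i$, so the operator kills $\chi_x$. If $x\in\Pi_j$ is not on $\ell$, then some $n(\alpha,1)$ fixes $x$, and again the operator kills $\chi_x$. The point $x_0$ is fixed by every $n(\alpha,0)$. What remains of the relation is thus $n(0,1)\chi_{x_0}=\chi_{x_0}$. But $n(0,1)$ moves the generic point $x_0$, which contradicts~\eqref{e42}.
\end{proof}

\subsection{Counting elements with a non-square unit}\label{s43}
Let $\mathcal E_v$ be the set of $t\in\Gamma\cap\Delta$ with the following two properties.
\begin{itemize}
\item Modulo $v$, the element $t$ has three distinct eigenvalues in $\F_q$, all squares.
\item It commutes with some $u\in\Gamma$ whose eigenvalues modulo $v$ are not all squares.
\end{itemize}

\begin{prop}
There is $\delta>0$ such that $\#(\mathcal E_v\cap\cS_Y)\ll Y^{4-\delta}$.
\end{prop}

\begin{proof}
Let $j\ge1$ and $r=3j+3$. Matrices congruent to $1$ modulo $\varpi^r$ act trivially on $\Pi_1,\dots,\Pi_j$, for any choice of basis. Fix a residue class in $K_v$ modulo $\varpi^r$ whose reduction has distinct square eigenvalues, and define the planes using an eigenbasis of a representative. Let $\Delta_1$ be the set of $y\in\Delta$ lying over this class.

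All $y\in\Delta_1$ act on the planes $\Pi_1,\dots,\Pi_j$ by the same diagonal matrix. Let $m$ be its order modulo scalars, so that $m\le(q-1)/2$. The orbits of $y$ on the generic points have length exactly $m$.

We first check that
\begin{equation}\label{e43}
\phi_x(y^m)\in\Psi\qquad\text{for }y\in\Delta_1,\ x\in\Pi_1\cup\dots\cup\Pi_j.
\end{equation}
In $\Gt$ write $y^m=s(\omega)s(n)s(y')$. Here $\omega\in K_v$ is a scalar, $n\in K_v$ is congruent to $1$ modulo $\varpi$ and fixes $x$, and $y'\in K'$ is trivial at $v$. The elements $s(\omega)$ and $s(y')$ commute with $g_x$, because $\G(k_v)$ is perfect. The element $g_x^{-1}s(n)g_x$ lies in $s(K_v)$, by the uniqueness of pro-$p$ lifts. So $g_x^{-1}y^mg_x\in\Delta$, which proves~\eqref{e43}.

Let $x_i\in\Pi_i$ be the point $(1:1:1)$. Let $\sigma\in\SL_3(\F_q)$ be a diagonal matrix whose entries are not all squares. The ratios of these entries are not all squares either, so $x_i$ and $\sigma x_i$ lie in different orbits of $y$. Let $\mathcal B(\sigma)$ be the set of $y\in\Delta_1$ such that
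\begin{equation}\label{e44}
\phi_{x_i}(y^m)=1\iff\phi_{\sigma x_i}(y^m)=1\qquad(1\le i\le j).
\end{equation}
Suppose that $t\in\mathcal E_v\cap\Delta_1$. Its commuting element $u$ is diagonal modulo $\varpi^r$, so it acts on all the planes by one such $\sigma$. By~\eqref{e41}, $t$ then belongs to $\mathcal B(\sigma)$.

Next we estimate the Haar measure of $\mathcal B(\sigma)$. Fix $y\in\Delta_1$ and let $c\in C_0$ be uniformly distributed. We have
\begin{equation}\label{e45}
(cy)^m=c\cdot ycy^{-1}\cdots y^{m-1}cy^{1-m}\cdot y^m.
\end{equation}
By~\eqref{e41} and~\eqref{e43}, $\phi_x((cy)^m)$ is therefore a product of fixed conjugates of the elements $\phi_{x'}(c)$, one for each $x'$ in the orbit of $x$, and of a fixed element of $\Psi$. Apply Proposition~\ref{s42} to the union of the orbits of the points $x_i$ and $\sigma x_i$, which has $2m<q$ points in each plane. It shows that the $2j$ elements in~\eqref{e44}, evaluated at $cy$, are independent and uniform in $\Psi$. So $\mathcal B(\sigma)$ has relative measure at most $\vartheta^j$ in $\Delta_1$, where $\vartheta=1-1/\#\Psi$.

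Let $N_1$ be the group of $c\in\Delta$ which are congruent to $1$ modulo $\varpi^r$ and satisfy $\phi_x(c)=1$ for all $x\in\Pi_1\cup\dots\cup\Pi_j$. Its index in $\Gah$ is at most $\exp(O(j))$. By~\eqref{e41} and~\eqref{e45}, the set $\mathcal B(\sigma)$ is a union of cosets $N_1y$.

Now let the residue class and $\sigma$ vary. We find that $\mathcal E_v$ is covered by $\exp(O(j))$ cosets of open subgroups of $\Gah$, whose Haar measures have sum at most $q^2\vartheta^j$. Lemma~\ref{s24} gives
$$
\#(\mathcal E_v\cap\cS_Y)\ll Y^4\big(\vartheta^j+\exp(O(j))\,Y^{-\delta_0}\big).
$$
It remains to take for $j$ a sufficiently small multiple of $\log Y$.
\end{proof}

\section{Proof of the theorem. The lower bound}

\subsection{From polynomials to elements}\label{s51}
By Propositions~\ref{s23},~\ref{s32} and~\ref{s33} there is a finite set $V$ of active places such that $\gg Y^2$ elements of $\cP(Y)$ are detected by a place in $V$.

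\begin{prop}
For a suitable shell and every $\epsilon>0$,
$$
\sum_{v\in V}\#(\mathcal E_v\cap\cS_Y)\gg_\epsilon Y^{4-\epsilon}.
$$
\end{prop}

\begin{proof}
Let $b\in\cP(Y)$ be detected by a place in $V$. We first construct $t'\in\G(\A)$ with characteristic polynomial $P_b$. At $v_0$ we take a diagonal matrix which differs from $a_Y$ by a bounded factor. At the other archimedean places and at the places in $\Sigma$ we use~\ref{s31}(ii). At a place $v\notin\Sigma$ which splits in $E$ we take the companion matrix.

Let $v\notin\Sigma$ be inert. By Hilbert's Theorem~90 there is $\beta\in R_v^\times$ with $\bar\beta=\beta/t$. By~\eqref{e31}, the form $\Tr(\beta x\bar y/P_b'(t))$ on $R_v$ is hermitian, and it is unimodular. All unimodular hermitian lattices of rank $3$ are isometric, so multiplication by $t$ gives an element of $K_v$.

For every finite $v$ we now have $t'_v\in K'_v$, and $K_v$ contains the maximal compact subgroup of the centralizer of $t'_v$. For $v\notin\Sigma$ the last property follows from~\ref{s31}(iv).

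The quasi-split inner form of $\G$ has a $k$-point with characteristic polynomial $P_b$~\cite{K1}. Let $\mathrm T$ be its centralizer. By~\cite[Theorem~6.6]{K2}, the obstruction to $t'$ being conjugate under $\G(\A)$ to an element of $\G(k)$ is a character of a subquotient of the group of Galois invariants in the dual torus of $\mathrm T$. This dual torus is $(\C^\times)^3/\C^\times$. The Galois group acts on it through a group containing $S_3$, which has no non-trivial fixed point. Hence
$$
t'=g_0^{-1}tg_0\quad\text{with }t\in\G(k),\ g_0\in\G(\A).
$$
We identify $\mathrm T$ with the centralizer of $t$, and $U$ with the group of units in $\mathrm T(k)$.

Normalize the measure on $\mathrm T(\A)$ so that the maximal compact subgroup of $\mathrm T(\A_f)$ has volume $1$, and use fixed measures at the archimedean places. By the class number formula for tori and the Brauer--Siegel theorem (see~\cite{Sh,UY}), the volume of $\mathrm T(k)\backslash\mathrm T(\A)$ is $\mathfrak f^{1/2+o(1)}$. Here $\mathfrak f$ is the norm of the Artin conductor of the character group of $\mathrm T$. Outside $\Sigma$ this conductor equals $\disc(b)$, so $\mathfrak f\asymp Y^4$. For a fixed compact neighbourhood $\cN$ of $1$ in $\G(k_\infty)$, the set
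$$
\mathcal T_b=\mathrm T(k)\backslash\mathrm T(\A)g_0(\cN\times K)\subset\mathrm T(k)\backslash\G(\A)
$$
therefore has volume $\gg Y^{2-\epsilon}$.

By strong approximation, a point of $\mathrm T(k)\backslash\G(\A)/K$ is the same as a pair $(t_1,g)$ modulo $\Gamma$, where $t_1$ is a $\G(k)$-conjugate of $t$ and $g\in\G(k_\infty)$. For the points of $\mathcal T_b$ we have $t_1\in K'$, the corresponding conjugate of $U$ lies in $\Gamma$, and $g^{-1}t_1g$ lies in a fixed shell around $a_Y$. Since $\Gamma\backslash\G(k_\infty)$ is compact, we may take $g$ in a fixed compact set. Then $t_1$ lies in a larger shell $\cS_Y$.

It remains to arrange that $t_1\in\Delta$. We have $\kappa(t_1)=\kappa(\hat y^{-1}t\hat y)$, where $\hat y\in\Gh$ is any lift of the finite part of the given point. Left translation by an element of $\mathrm T(k_{v_3})$ preserves $\mathcal T_b$ and its measure. It multiplies $\kappa(t_1)$ by the commutator in $\Gt$ of lifts of this element and of $t$. By~\ref{s22}(c) and~\ref{s31}(iii), this commutator can be made a generator of $\mu$. So $t_1\in\Delta$ on a fraction $1/e$ of $\mathcal T_b$.

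On this part of $\mathcal T_b$ we have $t_1\in\mathcal E_v\cap\cS_Y$, where $v\in V$ is a place detecting $b$. Each element $t_1$ accounts for a bounded volume, so there are $\gg Y^{2-\epsilon}$ such elements with trace $b$. Summing over $b$ proves the proposition.
\end{proof}

\subsection{End of the proof}\label{s52}
For small $\epsilon$ and large $Y$, Proposition~\ref{s51} contradicts Proposition~\ref{s43} applied to the finitely many $v\in V$. Hence $C_0=1$, so $C=\mu$, and part~A follows from~\ref{s22}(a).

By Margulis' arithmeticity theorem, every lattice in $\SL_3(\R)$ or $\SL_3(\C)$ comes from a group $\G$ as in part~A. Theorem~1 of~\cite{BL} gives the lower bound in part~B for any simple Lie group of real rank at least $2$. It gives the upper bound when the lattices in that group have the congruence subgroup property and the corresponding algebraic groups have the Margulis--Platonov property. Both hypotheses now hold, and part~B follows. \qed

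\section{Corollaries, problems, remarks}

\subsection{}
Part~A places no condition on $\G$ at the places other than $v_0$, so it also applies to products.

\begin{cor}
Let $H$ be a connected linear semi-simple Lie group without compact factors which has a factor locally isomorphic to $\SL_3(\R)$ or $\SL_3(\C)$. Then every irreducible lattice $\Gamma$ in $H$ has finite congruence kernel. The number $s_n(\Gamma)$ of its subgroups of index at most $n$ satisfies
$$
\log s_n(\Gamma)\asymp\frac{(\log n)^2}{\log\log n}.
$$
\end{cor}

\begin{proof}
The lattice is arithmetic, and part~A applies to it. The estimate is Lubotzky's theorem~\cite{L} for arithmetic groups with the congruence subgroup property.
\end{proof}

\subsection{}
The assumption of rank $2$ at $v_0$ enters in two places. It gives property~(T) in~\ref{s24}, and it gives a unit outside $U^2\cup tU^2$ in~\ref{s34}. The classes of $1$ and $t$ exist for every $b$, and they account for the two degenerate conditions $z_{11}=0$ and $m=0$. In $\mathrm{SU}(2,1)$ the centralizer of a hyperbolic element is virtually cyclic, so no further unit is available. This agrees with the existence of lattices in that group which have infinite congruence kernel.

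\subsection{}
We have not proved Serre's conjecture in general. The steps most closely tied to degree $3$ are the sieve in~\ref{s32}, which uses the linear bound for the number of cubic fields, and the cusp estimate in~\ref{s36}. This suggests the following problem.

{\it Prove the analogue of Proposition~\ref{s33} for the characteristic polynomials of an arbitrary simple group of higher rank.}

Our results also leave open the conjecture of~\cite{B} that the number of maximal lattices grows polynomially, and the question of~\cite{BL} whether $\log L_H(x)/(\log x)^2$ has a limit.

\end{document}
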